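\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title[The Betti Number Gap for Hyperk\"ahler Sixfolds]
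{The Gap in the Second Betti Number\\of Hyperk\"ahler Sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact irreducible hyperk\"ahler manifold $X$ of dimension six with $b_2(X)\ge 9$ is of $\mathrm{K3}^{[3]}$ type. Hence $b_2(X)\in\{3,4,5,6,7,8,23\}$, as in Guan's theorem for fourfolds. O'Grady's sixfold shows that the threshold $9$ is optimal. The proof combines Hodge--Riemann inequalities for Rozansky--Witten classes with the arithmetic of the vanishing cycles of a Lagrangian fibration.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

An \emph{IHS sixfold} is a simply connected compact K\"ahler manifold $X$ of dimension six whose holomorphic two-forms are the multiples of one symplectic form $\sigma$. The known examples are the deformations of $\mathrm{K3}^{[3]}$, of $\mathrm{Kum}_3$, and of O'Grady's manifold $\mathrm{OG6}$. They have $b_2=23$, $7$, and $8$.

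For fourfolds, Guan~\cite{Guan} proved both an upper bound and a gap: either $b_2=23$ or $b_2\le8$. For sixfolds, Fu, Wang, Wang, and Zheng~\cite[Theorem~1.1]{FWWZ} proved the upper bound $b_2\le23$. They obtained the gap when $c_2(X)$ is a polynomial in classes of degree two~\cite[Theorem~1.3]{FWWZ}.

Fu, Wang, and Zheng then showed that a sixfold with $b_2=23$ is of $\mathrm{K3}^{[3]}$ type~\cite[Theorem~1.1]{FWZsix}. In dimension $2n$ they proved $b_2\le 8n+13$ for $n\ge5$~\cite{FWZlin}, and $b_2\le23$ for $n\ge10$, with equality only for $\mathrm{K3}^{[n]}$ type~\cite{FWZhigh}. In dimension six these results leave open the values $9\le b_2\le22$. We exclude all of them.

\begin{theorem}\label{thm:main}
An IHS sixfold with $b_2\ge9$ is of $\mathrm{K3}^{[3]}$ deformation type. In particular, every IHS sixfold $X$ satisfies
\begin{equation}
 b_2(X)\in\{3,4,5,6,7,8,23\}.
\end{equation}
\end{theorem}

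The gap cannot be enlarged, since $8$ and $23$ both occur. We make no claim about the classification for $b_2\le8$. The theorem also improves~\cite[Theorem~1.2]{FWWZ}, which gives $H^3=0$ for $b_2\ge19$ and $H^{\mathrm{odd}}=0$ for $b_2=23$.

\begin{corollary}
If $X$ is an IHS sixfold with $b_2(X)\ge9$, then $H^{\mathrm{odd}}(X,\Q)=0$.
\end{corollary}

For the proof, suppose that $9\le b_2\le22$, and put $R=5760\int_X\sqrt{\td_X}$. The Hodge--Riemann relations with coefficients in tensor bundles give
\[
 3100<R\le3744,\qquad R\notin\{3120,3240,3360\}.
\]
Integrality of the Riemann--Roch polynomial then forces the weighted degree of the discriminant of a Lagrangian fibration $X\to\PP^3$ to be at most $12$, in a suitable normalization. This degree is a sum of at least twenty unit fractions, and the product of their denominators is the determinant of a Seifert form. We bound the determinant by means of a root system and find that the sum is too large. The main difficulty is to control the planes contained in the discriminant.

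The use of parabolic cohomology on a general line comes from~\cite{FWZlin}. Comparing its determinant with the weighted degree is the method of~\cite[Section~4]{FWZsix}, and root systems attached to tangent lines appear in~\cite{FWZhigh}. The additional ingredients are the inequalities of Section~\ref{sec:rw} and the analysis of planes in Lemma~\ref{lem:nonlinear} and Section~\ref{sec:planes}.

\medskip
\noindent\textbf{Dependence on recent work.}
From Section~\ref{sec:fibration} on, we use the SYZ theorem~\cite{EM,OAISYZ}, the theorem that the base is a projective space~\cite{OAIbase}, and results from~\cite{KOS,FWZsix,FWZhigh}. These are recent preprints. What we need from them is stated in Proposition~\ref{prop:input}.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:rw} restricts $R$. Section~\ref{sec:fibration} introduces the fibration, and Section~\ref{sec:lattice} its Seifert form and root system. Section~\ref{sec:planes} treats the planes in the discriminant. Section~\ref{sec:choice} chooses the fibration and bounds the length of the roots. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

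\section{Inequalities for Rozansky--Witten Invariants}\label{sec:rw}

We express $R$ and $\chi(\Omega^1_X)$ through two Rozansky--Witten numbers, which we then constrain by the Hodge--Riemann relations in degrees two and three.

Let $X$ be an IHS sixfold. Put $b=b_2(X)$, $\chi^p=\chi(\Omega_X^p)$, and $k=h^{3,1}-h^{1,1}$. By~\cite[Sections~2--3]{FWWZ},
\begin{equation}\label{eq:chi}
 \chi^1=b_3-3b+6-k,\qquad R=3948+19\chi^1+\chi^2,
\end{equation}
and $\chi^2=2+2h^{2,2}-(b_3+b_5)/2$. The odd Betti numbers of $X$ are divisible by $4$. Hence $R$ is an integer and $R\equiv\chi^1\pmod 2$.

Every representation $B$ of $\mathrm{Sp}_6(\C)$ defines a hyperholomorphic bundle on $X$, the standard representation $E$ giving $T_X$. Let $\cA=\bigoplus_B H^*(X,B)\otimes B^\vee$, the sum being over the irreducible $B$. This is a graded commutative algebra, and $H^*(X,B)$ is the space of invariants in $\cA\otimes B$. Thus cohomology classes are tensors with entries in $\cA$.

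By Verbitsky~\cite{Verbitsky}, the Dolbeault Laplacians of a hyperk\"ahler metric commute with the Lefschetz $\mathfrak{sl}_2$ of $\bar\sigma$ and with the antilinear operator given by the quaternionic structure. The latter induces an antilinear algebra automorphism $u\mapsto\bar u$ of $\cA$, whose square is $(-1)^{\deg}$.

Let $\alpha\in H^1(X,\Sym^3E)$ be the Atiyah class, scaled to be real. Fix a unitary symplectic basis $e_1,e_2,e_3,e_{\bar1},e_{\bar2},e_{\bar3}$ of $E$. For each index $c$, the tensor $(\alpha_{abc})_{a,b}$ lies in $\cA^1\otimes\mathfrak{sp}_6$ and acts on any $B$ by a matrix $A_c$. Naturality of the Atiyah class gives
\begin{equation}\label{eq:invariance}
 A_c\beta=0\qquad\text{for all }\beta\in H^*(X,B).
\end{equation}
For $\beta=\alpha$ this is the Jacobi identity~\cite{Kapranov}. Put $C_B=\sum_cA_cA_c^*$ and $M=C_E$. The class $\Theta=\tr M$ generates $H^2(X,\mathcal O_X)$. For $u\in\cA^{2j}$, write $\langle u\rangle\Theta^j$ for the invariant part of $u$. We identify invariant elements with numbers in this way. Since $H^0(X,B)=0$ for nontrivial irreducible $B$, the Hodge--Riemann relations say that
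\begin{equation}\label{eq:HR}
 \begin{aligned}
 \langle u\bar u\rangle&>0 &&\text{if }0\ne u\in\cA^1,\\
 \langle u\bar u\rangle&<0 &&\text{if }0\ne u\in\cA^2\text{ and }\langle u\rangle=0,\\
 \langle u\bar u\rangle&\le0 &&\text{if }u\in\cA^3\text{ and }\langle u\cA^1\rangle=0.
 \end{aligned}
\end{equation}

Set $x=\tr M^2$ and $y=\tr M^3$. Contractions of copies of $\alpha$ obey the rules for a metric Lie algebra of dimension $-6$, with Casimir operator $M$ and trace $-\tr$ on the adjoint representation~\cite{Kapranov,RW}. In particular, a chord diagram with two chords, evaluated on $E$, gives $x$ if the chords do not cross and $x/2$ if they do. A diagram with three chords gives $y,y/2,y/4,0$ if it has $0,1,2,3$ crossings. The numbers of such diagrams are $5,6,3,1$.

\begin{lemma}\label{lem:Rchi}
We have $R(1-3x)=2880$ and $\chi^1=\frac35Rx-\frac{18}5Ry-120$.
\end{lemma}
\begin{proof}
Let $p_j=j!\operatorname{ch}_j(T_X)$. Up to a common factor, the integral of a monomial in the $p_j$ is the sum over all ways of pairing the spokes of the corresponding wheels~\cite{HS}. Therefore
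\[
 \int_X(p_2^3,\ p_2p_4,\ p_6)=c\,\bigl(1-6x+8y,\ \tfrac52x-10y,\ \tfrac{35}4y\bigr).
\]
From $\sqrt{\td_X}=\exp(-p_2/48+p_4/5760-p_6/362880)$ we get $c=-576R/5$. Riemann--Roch now gives $4=R(1-3x)/720$ and $\chi^1=24-R/20+3Rx/4-18Ry/5$.
\end{proof}

The first inequality below is due to Beckmann--Song and Sawon~\cite{BS,Sawon}.

\begin{lemma}\label{lem:degreetwo}
We have $x\le1/(b+4)$ and $k\le(126x-3)/(2-9x)$. In particular,
\begin{equation}\label{eq:Rrange}
 3100<R\le\frac{2880(b+4)}{b+1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $B$ be irreducible. Choose an orthonormal basis $(\beta_i)$ of $H^1(X,B)$ and put $\pi_B=-\sum_i\beta_i\beta_i^*$. This matrix is Hermitian. Since the entries of the $\beta_i$ anticommute, $\pi_B^2=\Theta\pi_B$. Also $\tr\pi_B=-h^1(B)$, and $C_B\pi_B=0$ by~\eqref{eq:invariance}. The matrix
\[
 Z=C_B-\frac{\tr C_B}{\dim B+h^1(B)}\,(\Theta-\pi_B)
\]
is Hermitian and traceless, so its entries have no invariant part. By~\eqref{eq:HR},
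\begin{equation}\label{eq:casimir}
 \tr Z^2=\tr C_B^2-\frac{(\tr C_B)^2}{\dim B+h^1(B)}\le0.
\end{equation}
For $B=E$ we have $h^1(B)=b-2$, which gives the first inequality.

Let $B$ be the primitive part of $\Lambda^3E$, so that $\dim B=14$ and $h^1(B)=k$. Its weights show that, for $A\in\mathfrak{sp}_6$,
\[
 \tr_BA^2=5\tr_EA^2,\qquad \tr_BA^4=6(\tr_EA^2)^2-7\tr_EA^4.
\]
Polarizing and contracting gives $\tr C_B=5$ and $3\tr C_B^2-\frac52x=6(1-2x)-\frac{35}2x$. Thus $\tr C_B^2=2-9x$, and~\eqref{eq:casimir} is the second inequality. As $k\ge0$, it implies $x\ge1/42$. Lemma~\ref{lem:Rchi} now yields~\eqref{eq:Rrange}.
\end{proof}

Let $B_0\subset\Lambda^3E\otimes\Sym^2E\subset E^{\otimes5}$ be the irreducible representation of highest weight $(3,1,1)$. The next lemma will show that certain classes in $H^3(X,B_0)$ are primitive.

\begin{lemma}\label{lem:contraction}
If $\beta\in H^1(X,B_0)$, every contraction of two indices of $\beta$ with two indices of $\alpha$ vanishes.
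\end{lemma}
\begin{proof}
Let $D^{ij}$ be the contraction of the factors $i,j$ with $\alpha$, and let $A_c^{(4)}$ be the action of $A_c$ on the fourth factor alone. Write $(u,u')=\sum_Iu_I\bar u'_I$ and $|u|^2=(u,u)$. We claim that
\begin{equation}\label{eq:positive}
 \sum_c(A_c\xi,A^{(4)}_c\xi)=2\sum_{i=1}^3|D^{i4}\xi|^2+\tfrac12|D^{45}\xi|^2\qquad(\xi\in B_0).
\end{equation}
A sesquilinear form on $B_0$ is determined by its values on highest weight vectors. As the basis of $E$ is arbitrary, we may take for $\xi$ the unit multiple of $(e_1\wedge e_2\wedge e_3)\otimes e_1^2$. Put $h_{ab}=\sum_c\alpha_{abc}\bar\alpha_{abc}$. The Jacobi identity gives
\[
 \sum_c\alpha_{i\bar ic}\,\bar\alpha_{1\bar1c}=h_{1i}-h_{1\bar i}\qquad(1\le i\le3).
\]
On the left of~\eqref{eq:positive}, the action on the first three factors contributes $\sum_i(h_{1i}-h_{1\bar i})$. The fourth factor contributes $\sum_i(h_{1i}+h_{1\bar i})$, and the fifth $h_{1\bar1}=h_{11}/2$. The total is $2\sum_ih_{1i}+h_{11}/2$, which is the right side.

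Now substitute $\beta$ for $\xi$. The left side vanishes by~\eqref{eq:invariance}. The entries of $D^{ij}\beta$ have no invariant part, because $B_0\not\simeq\Sym^3E$. Hence~\eqref{eq:HR} gives $D^{i4}\beta=D^{45}\beta=0$. The other contractions vanish by the symmetries of $\beta$.
\end{proof}

\begin{proposition}\label{prop:degreethree}
We have $y\ge5x^2/9$. Moreover, for $\varepsilon=1/(b+4)$,
\begin{equation}\label{eq:degreethree}
 y\,(\varepsilon-x+3\varepsilon^2+4\varepsilon x-2y)\ge5\varepsilon^2x^2.
\end{equation}
\end{proposition}
\begin{proof}
Let $w=M-\varepsilon(\Theta-\pi_E)$ with $\varepsilon=1/(b+4)$, or $w=M-\varepsilon\Theta$ with $\varepsilon=1/6$. In both cases
\[
 \tr w=0,\quad \tr w^2=x-\varepsilon,\quad \tr M^2w=y-\varepsilon x,\quad \tr Mw^2=y-2\varepsilon x+\varepsilon^2.
\]
We use Lie algebra notation, in which symmetric and exterior powers of $E$ are interchanged. Consider the cubic polynomials with values in two-forms
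\[
 F_1(v)=(\operatorname{ad}v)^3,\qquad F_2(v)=w(v,v)\operatorname{ad}v.
\]
Both are killed by contraction with $v$. Their Laplacians are $\triangle F_1=-5M\operatorname{ad}v$ and $\triangle F_2=4w\operatorname{ad}v$. In dimension $-6$ one has $\triangle(|v|^2G)=-8G$ for linear $G$. So $F_i'=F_i+\frac18|v|^2\triangle F_i$ is harmonic and is killed by contraction with $v$. It is therefore totally traceless and defines a real class in $H^3(X,B_0)$.

In each $F_i$ some copy of $\alpha$ has two free indices. By Lemma~\ref{lem:contraction}, the $F_i'$ are orthogonal to $H^1(X,B_0)$, so their entries are orthogonal to $\cA^1$.

Pair two cubic polynomials by summing over the six matchings of their arguments. This is a positive multiple of complete contraction. The latter agrees with $\langle(u,u')\rangle$ on real tensors, as one sees by computing the square $\tr w^2$ of $\alpha\otimes w$ in both ways. The rules for chord diagrams give
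\[
 F_1\cdot F_1=-\tfrac52y,\qquad F_1\cdot F_2=5\tr M^2w,\qquad F_2\cdot F_2=2\tr w^2-4\tr Mw^2.
\]
Moreover $F_i'\cdot F_j'=F_i\cdot F_j+\frac18\triangle F_i\cdot\triangle F_j$, and $(w\operatorname{ad}v)\cdot(w'\operatorname{ad}v)=-\tr Mww'$. By~\eqref{eq:HR}, the matrix
\[
 -(F_i'\cdot F_j')=\begin{pmatrix}\frac{45}8y&-\frac{15}2\tr M^2w\\[1mm]-\frac{15}2\tr M^2w&6\tr Mw^2-2\tr w^2\end{pmatrix}
\]
is positive semidefinite. Hence $y\ge0$, and the determinant gives~\eqref{eq:degreethree} for both values of $\varepsilon$. For $\varepsilon=1/6$ this implies $y/4\ge5x^2/36$.
\end{proof}

\begin{corollary}\label{cor:R}
If $9\le b\le22$, then $3100<R\le3744$ and $R\notin\{3120,3240,3360\}$.
\end{corollary}
\begin{proof}
The range follows from~\eqref{eq:Rrange}. The three values correspond to $x=1/39,1/27,1/21$, so $k\le1$. By Lemma~\ref{lem:Rchi}, \eqref{eq:chi}, and Proposition~\ref{prop:degreethree}, the number $Y=18Ry/5$ is an even integer with
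\[
 2Rx^2\le Y\le R/5-701+3b.
\]
Together with~\eqref{eq:Rrange}, this leaves five cases. In each, the left side of~\eqref{eq:degreethree} increases with $Y$ in the allowed range. The last row of the table is its ratio to the right side at the largest $Y$, rounded up.
\[
 \begin{array}{c|ccccc}
 (R,b)&(3240,21)&(3240,22)&(3360,15)&(3360,16)&(3360,17)\\\hline
 Y\le&10&12&16&18&22\\
 \text{ratio}&0.94&0.97&0.88&0.87&0.87
 \end{array}
\]
All five cases violate~\eqref{eq:degreethree}.
\end{proof}

\section{The Lagrangian Fibration and Its Discriminant}\label{sec:fibration}

We collect the known facts about Lagrangian fibrations that we need, and show that the discriminant has a nonlinear component.

From now on assume $9\le b\le22$, and put $t=b-2$. Let $q$ be the primitive integral Beauville--Bogomolov--Fujiki form on $L=H^2(X,\Z)$. Define $v>0$ by
\begin{equation}\label{eq:fujiki}
 \int_Xu^6=R\,\bigl(v\,q(u)/2\bigr)^3.
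\end{equation}
Let $\lambda\in L$ be primitive and isotropic; it will be chosen in Section~\ref{sec:choice}. Write $q(\lambda,L)=d\Z$ and $s=vd$, and choose $\eta\in L$ with $q(\eta,\lambda)=d>0$. Let $T=\lambda^\perp/\Z\lambda$, with the form $q$. Determinants are taken in absolute value.

\begin{proposition}\label{prop:input}
After a deformation, $X$ is projective of Picard number two and has a non-isotrivial Lagrangian fibration $f\colon X\to\PP^3$ with $f^*\mathcal O(1)=\pm\lambda$. Let $\Delta$ be its discriminant divisor, and let $\ell$ be a general line, meeting $\Delta$ in points $p_i$. Let $F$ be a smooth fiber and $\Lambda=H_1(F,\Z)$. Let $\theta$ be the alternating form $\pm\eta|_F$ on $\Lambda$, and $D>0$ its Pfaffian. Let $g_i$ be the monodromy at $p_i$ and $\Lambda_i\subset\Lambda$ the saturation of $(g_i-1)\Lambda$. For a suitable sign of $\theta$, the following hold.
\begin{enumerate}
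\item[\textup{(i)}] The fiber $X_{p_i}$ is reduced, of type \textup{I}, \textup{II}, \textup{III}, or \textup{IV}, and $H_1(X_{p_i},\Z)=\Lambda/\Lambda_i$. Its normalization is a union of $\PP^1$-bundles over abelian surfaces. Under the identification of $T_{\PP^3}$ with the Hodge bundle, holomorphic vector fields near $p_i$ have norm $O(\operatorname{dist}(\cdot,\Delta)^{-1/3})$.
\item[\textup{(ii)}] Put $w_i=\frac1{2D}\sum_Z\mu_Z\int_Z\eta^2$, where $Z$ runs over the components of the singular locus of $X_{p_i}$ and $\mu_Z$ is the transverse Milnor number. Then $D(\sum_iw_i)^3=72R/5$.
\item[\textup{(iii)}] In type \textup{I}, $\Lambda_i=\Z\gamma_i$ and $g_i\xi=\xi+w_i\theta(\xi,\gamma_i)\gamma_i$. In types \textup{II}, \textup{III}, \textup{IV}, the lattice $\Lambda_i$ has rank two, $g_i$ has order $6,4,3$, and $c_i=\det(g_i-1\mid\Lambda_i)$ is $1,2,3$. Here $\mu_Z=c_i+1$, and $\theta|_{\Lambda_i}$ has Pfaffian $(c_i+1)/w_i$.
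\item[\textup{(iv)}] The parabolic cohomology $H^1(\ell,j_*\Lambda_\Q^\vee)$ is an orthogonal sum $T_\Q\oplus W$. The space $W$ is definite, and it is zero or irreducible under the monodromy of the family of lines.
\item[\textup{(v)}] With $r=\dim W$, one has $\kappa:=\sum_i\operatorname{rk}\Lambda_i=12+t+r\le36$.
\end{enumerate}
\end{proposition}

The fibration is constructed from~\cite{EM,OAIbase} in~\cite[Proposition~2.1]{FWZlin} and~\cite[Lemma~2.1]{FWZsix}. For (i) and (iii), see~\cite[Corollary~1.2]{KOS}, \cite{Kim}, and~\cite[Section~2.3, Lemma~3.4, and the proof of Lemma~4.1]{FWZsix}. Part (ii) is Ehrhard's formula~\cite{Ehrhard}, as stated in~\cite[(2.5)]{FWZsix}; it is unaffected by rescaling the polarization. Non-isotriviality, (iv), and the equality in (v) are~\cite[Lemma~2.2, Proposition~2.6, and Lemma~2.7]{FWZhigh}. The inequality in (v) is~\cite[Proposition~3.1]{FWZsix}. The last two papers have the standing assumptions $b_2=23$ and $n\ge6$, respectively. The proofs of the statements quoted here apply to all sixfolds with $b_2\ge7$.

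The class $\sigma$ vanishes on the components of every fiber, and the transcendental Hodge structure of $X$ is simple. Hence $\lambda^\perp$ restricts to zero in $H^2(X_o,\Q)$ for every $o\in\PP^3$.

A vertical prime divisor has class proportional to $\lambda$, so it contains every fiber that it meets. Thus each component of $\Delta$ has irreducible preimage. It follows that $\eta$ has the same degree $\pm\delta_i$, with $\delta_i\in\Z_{>0}$, on all rulings of $X_{p_i}$. Computing $\eta^3\cdot X_{p_i}=\pm6D$ on the normalization, as in~\cite[Lemma~4.6]{FWZsix}, gives
\[
 w_i=\frac1{\delta_i}\ \text{ in type I},\qquad w_i=\frac1{\delta_i}+\frac1{c_i\delta_i}\ \text{ otherwise}.
\]
Let $a_1,\dots,a_\kappa$ be the list of all these denominators. By~\eqref{eq:fujiki} and Proposition~\ref{prop:input}(ii),
\begin{equation}\label{eq:sum}
 D=\frac{s^3R}{120},\qquad \sum_{j=1}^\kappa\frac1{a_j}=\frac{12}s.
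\end{equation}
In particular $v$ is rational.

\begin{lemma}\label{lem:nonlinear}
The divisor $\Delta$ is not a union of planes.
\end{lemma}
\begin{proof}
Suppose that it is. The derivative of the period map is a nonzero section $C$ of $\Sym^3\Omega^1$ outside $\Delta$, the Donagi--Markman cubic~\cite{DM}. In affine coordinates the Schwarz lemma gives
\[
 |C_{ijk}|\le\mathrm{const}\cdot\operatorname{dist}(\cdot,\Delta)^{-1}\,\|\partial_j\|\,\|\partial_k\|,
\]
with Hodge norms on the right. By Proposition~\ref{prop:input}(i), $C$ has at most simple poles along $\Delta$.

We claim that $C$ has order at least $-2$ at every point $o$. The Hodge area of a disc in a line is a constant times the integral of $\sigma\bar\sigma\omega^2$ over its preimage, where $\omega$ is a K\"ahler form. By flatness the preimages of lines form a continuous family of four-dimensional cycles, whereas $\dim X_o=3$. So the area tends to zero as the disc shrinks to $o$. Let $z$ range over a ball which avoids the tangent cone of $\Delta$ at $o$. Then $\epsilon^2\|\partial_j\|^2(o+\epsilon z)\to0$ in $L^1$ as $\epsilon\to0$. Hence $\epsilon^3C_{ijk}(o+\epsilon z)\to0$ in $L^1$, which proves the claim.

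In homogeneous coordinates the coefficients of $C$ are rational functions of degree $-3$. The residue of such a coefficient along a plane of $\Delta$ has degree $-2$ and order at least $-1$ everywhere. The residue of the latter along a line has degree $-1$ and no poles, so it vanishes. A function of negative degree without poles is zero. Thus the first residues vanish too, and $C=0$, a contradiction.
\end{proof}

\section{The Seifert Form and the Root System}\label{sec:lattice}

We describe the parabolic cohomology by thimbles and bound the product of the $a_j$ in terms of a root system.

Choose distinguished paths from a base point of $\ell$ to the $p_i$. Let $\cM=\bigoplus_i\Lambda_i$ be the group of thimbles along these paths. Define $\partial\colon\cM\to\Lambda$ and $z\colon\Lambda\to\cM$ by
\[
 \partial n=\sum_in_i,\qquad z(\xi)_i=(g_i-1)g_{i-1}\cdots g_1\xi.
\]
Thus $z(\xi)$ is the loop around all the $p_i$ with coefficient $\xi$. It lies in $K=\ker\partial$. Define a form on $\Lambda_i$ by $S_i((g_i-1)\xi,n)=\theta(\xi,n)$ for $\xi\in\Lambda_\Q$. By Proposition~\ref{prop:input}(iii), it is integral, with Smith invariants $\delta_i$ in type I and $\delta_i,c_i\delta_i$ otherwise. In particular $\theta(\Lambda,\Lambda_i)\subset\delta_i\Z$, so $\delta_i\mid D$. The Seifert form is
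\[
 S(n,n')=\sum_iS_i(n_i,n'_i)-\sum_{j<i}\theta(n_j,n'_i).
\]
Direct computation gives
\begin{equation}\label{eq:seifert}
 S(n,n')-S(n',n)=-\theta(\partial n,\partial n'),\qquad S(z(\xi),n)=\theta(\xi,\partial n).
\end{equation}
The off-diagonal blocks of $S$ can be cleared by integral row operations. Hence $S$ has the same cokernel as $\operatorname{diag}(a_1,\dots,a_\kappa)$, and its radical modulo any integer is the sum of the radicals of the $S_i$.

Let $P$ be the quotient of $K$ by the saturation of $z(\Lambda)$. It is an integral lattice with the symmetric form $(\ ,\ )$ induced by $S$. Up to sign, $P_\Q=T_\Q\oplus W$ is the parabolic cohomology with its cup product. On $T$ this product is $\frac1{2D}\int_Xuu'\eta^2\lambda^2=q(u,u')/d$. Let $T^\vee$ be the dual of $T$ with respect to $q/d$, and put $P_W=P\cap W$.

Let $B^\circ\subset\PP^3$ be the complement of a closed set of codimension two, such that $\Delta\cap B^\circ$ is smooth and $f$ is equisingular along it. For a prime $p$, put $\cR=R^1f_*\F_p$ on $B^\circ$. Proposition~\ref{prop:input}(i) gives an exact sequence
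\begin{equation}\label{eq:RQ}
 0\to\cR\to j_*\Hom(\Lambda,\F_p)\to\cQ\to0,
\end{equation}
where $\cQ$ is a local system on $\Delta\cap B^\circ$ with stalks $\Hom(\Lambda_i/(g_i-1)\Lambda,\F_p)$.

The first three parts of the next lemma adapt~\cite[Section~4]{FWZsix} to our normalization.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item[\textup{(i)}] The map $\partial$ is surjective.
\item[\textup{(ii)}] The orthogonal projection of $P$ to $T_\Q$ is $T^\vee$.
\item[\textup{(iii)}] The product $\prod_ja_j$ divides $D^4\det P=D^4d^t\det P_W/\det T$.
\item[\textup{(iv)}] Let $n$ be a power of $2$, and suppose that $\theta$ has rank four modulo $2$. If $m$ Smith invariants of $P$ are not divisible by $n$, then at least $m+8$ of the $a_j$ are not divisible by $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complement of $f^{-1}(B^\circ)$ has codimension two, so removing it does not change $H^1$ or $H^2$. Since $X$ is simply connected and $\lambda$ is primitive, the Leray sequence gives $H^0(B^\circ,\cR)=0$. This group is $\Hom(\Lambda/\partial\cM,\F_p)$, which proves (i).

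Classes in $\lambda^\perp$ vanish integrally on the fibers over $B^\circ$, because $H_1$ of these fibers is torsion-free. The Leray sequence therefore embeds $T/p$ in $H^1(B^\circ,\cR)$. By~\eqref{eq:RQ} and the Zariski--Lefschetz theorem, this group injects into
\[
 H^1(\ell,\cR)=\Hom(K/z(\Lambda),\F_p).
\]
As $p$ is arbitrary, $K\to\Hom(T,\Z)$ is onto. This is (ii).

In a basis adapted to the saturation of $z(\Lambda)$ and to $K$, the matrix of $S$ is block anti-triangular. The middle block is the form on $P$. By (i) and~\eqref{eq:seifert}, the determinants of the two outer blocks divide $D^2$. This gives (iii).

For (iv), work over $\Z_2$. Choose $\xi_1,\dots,\xi_4$ on whose span $\theta$ is unimodular, and $m_i\in\cM$ with $\partial m_i=\xi_i$. The form $S$ is unimodular on the span of the $z(\xi_i)$ and the $m_i$. Each element of $K$ becomes orthogonal to this span after adding a combination of the $z(\xi_i)$. So the matrix of $S$ on a suitable family of vectors is the sum of a unimodular block of size eight and the form on $P$.
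\end{proof}

Let $\ell$ pass very close to a point $o$, and choose the paths so that the $p_i$ near $o$ are consecutive. A \emph{local relation} at $o$ is an element of $K$ supported on these $p_i$. It represents a cycle in a neighborhood of $X_o$. Hence it is orthogonal to $T$, and its class lies in $P_W$.

\begin{lemma}\label{lem:rankfour}
For all but finitely many $o$, the lattices $\Lambda_i$ with $p_i$ near $o$ span a sublattice of rank at most four.
\end{lemma}
\begin{proof}
The locus $df=0$ has finite image. For $o$ outside it, the Hamiltonian vector fields of local functions on the base generate a connected commutative algebraic group $G$ which acts on $X_o$ without fixed points. A closed orbit $O$ is an abelian variety of positive dimension. Sweeping by a loop in $G$ defines a map $H_1(X_o)\to H_2(X_o)$, and an ample class is a nondegenerate form on $H_1(O,\Q)$. Hence $H_1(O,\Q)$ injects into $H_1(X_o,\Q)$. The latter group is a quotient of $\Lambda_\Q$ in which the given $\Lambda_i$ vanish.
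\end{proof}

Now let $\ell$ be close to a general tangent line of a nonlinear component of $\Delta$. The two nearby points have the same monodromy, say $g_1=g_2$. Take $u=\gamma_1$ in type I. Otherwise take $u$ such that $u,g_1u$ is a basis of $\Lambda_1$. Then $S_1(u,u)=\delta_1$, and the local relation $\rho=(u,-u)$ satisfies
\begin{equation}\label{eq:root}
 \rho\in P_W,\qquad(\rho,\rho)=2\delta_1,\qquad(\rho,P)\subset\delta_1\Z.
\end{equation}
By Lemma~\ref{lem:nonlinear} such components exist. Choose one for which $\ord_2\delta_1$ is minimal, and put $N=\delta_1$. Then $N\mid D$. Let
\[
 \Phi=\{\rho\in P_W:\ (\rho,\rho)=2N,\ (\rho,P)\subset N\Z\}.
\]
This is a nonempty simply laced root system, stable under monodromy. By Proposition~\ref{prop:input}(iv), it spans $W$ and its irreducible components are isomorphic. Let $Q\subset Q^*$ be its root and weight lattices, and let $e$ be the exponent of $Q^*/Q$. Then
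\begin{equation}\label{eq:weights}
 Q\subset P_W\subset\operatorname{pr}_W(P)\subset Q^*,\qquad (Q^*,Q^*)\subset\tfrac Ne\Z,\qquad\det Q=N^r[Q^*:Q].
\end{equation}

\section{Planes in the Discriminant}\label{sec:planes}

We want to show that $N$ essentially divides $e$. If it does not, the form on $P$ modulo some prime is carried by the planes in $\Delta$ alone. In this section we prove that the planes can carry rank at most four.

Let $\widetilde P_W\subset K$ be the preimage of $P_W$. An element of the stalk $\cQ_{p_i}$ is a linear form on $\Lambda_i$, and hence on $\cM$.

\begin{lemma}\label{lem:residues}
Let $\Pi_1,\dots,\Pi_\nu$ be distinct planes in $\Delta$, and let $\epsilon_i$ be a nonzero element of the stalk of $\cQ$ at $\ell\cap\Pi_i$. Suppose that the restrictions of the $\epsilon_i$ to $\widetilde P_W$ span a space of dimension at most $c$. Then $\nu\le c(c+1)/2$. If $c=5$ and $\nu\ge14$, the planes have a common point.
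\end{lemma}
\begin{proof}
Call a combination of the $\epsilon_i$ \emph{null} if it vanishes on $\widetilde P_W$. If some $\epsilon_i$ occurs in no null combination, we discard it and lower $c$ by one. Once the bound is proved, this cannot happen for $c=5$ and $\nu\ge14$.

A null combination is a linear form on $T^\vee$, so it is given by an element of $T/p\subset H^1(B^\circ,\cR)$. This element vanishes on $\ell\setminus\Delta$, hence on $B^\circ\setminus\Delta$. By~\eqref{eq:RQ}, the combination extends to a global section of $\cQ$. Thus each $\epsilon_i$ extends over $\Pi_i^\circ=\Pi_i\cap B^\circ$.

Consider the Leray spectral sequence with supports in $\Pi_i^\circ$. Its abutment in degree two is $\F_p$, because $f^{-1}(\Pi_i)$ is irreducible, and this is accounted for by $E_2^{2,0}$. Therefore
\[
 d_2\colon E_2^{1,1}=H^0(\Pi_i^\circ,\cQ)\longrightarrow E_2^{3,0}=H^1(\Pi_i^\circ,\F_p)
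\]
is injective. Let $\chi_i\in\bigoplus_\Sigma\F_p$ be the vector of residues of $d_2\epsilon_i$ along the irreducible curves $\Sigma\subset\PP^3\setminus B^\circ$. Its support lies in $\Pi_i$. It is not contained in a line, since the affine plane is simply connected. So the support determines $\Pi_i$.

A null combination comes from $H^2(X,\F_p)$, so its image under $d_2$ in $H^3(B^\circ,\F_p)$ is zero. The same combination of the $\chi_i$ then vanishes. Hence the $\chi_i$ span a space of dimension at most $c$. Choose at most $c$ curves $\Sigma_a$ whose coordinates embed this space.

Two vectors $\chi_i$ involving the same single $\Sigma_a$ would be proportional, so at most $c$ of them involve only one $\Sigma_a$. Two distinct curves lie in at most one plane, so at most $\binom c2$ involve more than one. This proves the bound.

If $c=5$ and $\nu\ge14$, at least nine planes contain two of the $\Sigma_a$, and then none contains three. We may assume that all pairs except possibly $\{\Sigma_4,\Sigma_5\}$ lie in planes, all distinct. Each $\Sigma_a$ is then a line. For $a\ge3$ the lines $\Sigma_1,\Sigma_2,\Sigma_a$ meet pairwise without being coplanar, so they are concurrent. Every $\Pi_i$ contains some $\Sigma_a$, and hence the common point.
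\end{proof}

\begin{proposition}\label{prop:planes}
Let $p$ be a prime such that $p\mid N$ and $(P_W,P)\subset p\Z$.
\begin{enumerate}
\item[\textup{(i)}] The form on $P/p$ has rank at most four. If the rank is four, then $\theta$ has rank four modulo $p$, and exactly twelve of the $a_j$ are prime to $p$.
\item[\textup{(ii)}] Suppose that $p=2$, that the rank is four, that $4\mid N$, and that $(P_W,P)\subset4\Z$. Then at most fourteen of the $a_j$ are not divisible by $4$.
\end{enumerate}
\end{proposition}
\begin{proof}
By~\eqref{eq:root} and the choice of $N$, we have $p\mid\delta_i$ on every nonlinear component. Let $\overline\cM=\bigoplus\overline\Lambda_i$ be the quotient of $\cM$ by the radical of $S$ modulo $p$. Only planes contribute to it, and its dimension is the number of $a_j$ prime to $p$.

Let $\overline K\subset\overline\cM$ be the image of $K$, let $\cN$ be its radical, and put $u=\dim\cN$. The rank to be bounded is $\dim\overline K-u\le\dim\overline\cM-2u$. For $n\in\cN$ we have $S(n,\cdot)=\varphi\circ\partial$ for a unique $\varphi$. This embeds $\cN$ in $\Hom(\Lambda,\F_p)$. The forms $\varphi$ vanish on the $\Lambda_i$ of the nonlinear components, so $u\le5$. By hypothesis $\widetilde P_W$ maps into $\cN$. In particular $\cN$ contains the image
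\[
 V=\{\theta(\xi,\cdot)\bmod p:\ \xi\in\Lambda\}
\]
of $z(\Lambda)$. This is a symplectic monodromy representation, of dimension $2h\le4$.

The natural map $\overline\Lambda_i\to V$ is injective if $\dim\overline\Lambda_i=2$. Whenever it is injective, its image is $(g_i-1)V$, by the definition of $S_i$. Since these images span $V$, the representation $V$ has no trivial quotient.

\smallskip
\emph{Step 1: $V$ is supported on at most $h$ pencils.}
Fix a general plane $H$. For $o\in H$, take a general line of $H$ through $o$. Let $C_o$ be the quotient of $\Lambda$ by the $\Lambda_i$ at its points other than $o$. Projection from $o$ shows that the corresponding $g_i$ generate a normal subgroup of the monodromy group. So $C_o$ is a monodromy representation. The lattices $\Lambda_i$ of all components of $\Delta\cap H$, other than lines through $o$, vanish in it.

Put $\cN_o=\cN\cap\Hom(C_o,\F_p)$. A local relation at $o$ is $S$-orthogonal to the thimbles away from $o$. Its image therefore lies in $\cN_o$.

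Let $\ell$ vary in the pencil of lines through a general point of $H$, taken as base point. The braid monodromy around a critical line is supported near one point $o$, so it changes each element of $\cM$ by a local relation at $o$. The product of these braids is the full twist, which changes $n$ by $\pm z(\partial n)$. Since $\partial$ is onto, $V\subset\sum_o\cN_o$.

Call $o$ \emph{special} if $\Hom(C_o,\F_p)$ and $V$ have a nontrivial composition factor in common. Such a factor is ramified along at least two lines, all through $o$. So it determines $o$, and its dual determines the same point. As $V$ is symplectic, there are at most $h$ special points. Modulo the spaces $\Hom(C_o,\F_p)$ with $o$ special, the image of $V$ has only trivial composition factors, and is therefore zero. Thus
\begin{equation}\label{eq:special}
 V\subset\sum_{o\text{ special}}\Hom(C_o,\F_p).
\end{equation}

\smallskip
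\emph{Step 2: planes through the special points.}
Let $c$ be the codimension of $V+\sum_{o\text{ special}}\cN_o$ in $\cN$. Then $2h+c\le u\le5$. By Lemma~\ref{lem:rankfour}, the local relations at $o$ have corank at most four in the group of thimbles near $o$. So the planes through $o$ contribute at most $4+\dim\cN_o$ to $\dim\overline\cM$.

If $o\ne o'$ are special, a form in $\cN_o\cap\cN_{o'}$ vanishes on every $\overline\Lambda_i$ except that of a plane through both points, and such a plane has been counted twice. Hence the planes through the special points contribute at most $4h+u-c$ in all.

\smallskip
\emph{Step 3: the other planes.}
Suppose that $\nu$ further planes have $\overline\Lambda_i\ne0$. By~\eqref{eq:special}, they satisfy $\theta(\Lambda,\Lambda_i)\subset p\Z$. So $\overline\Lambda_i$ is spanned by one vector $n_i$, and $\epsilon_i=S(\cdot,n_i)$ is a nonzero element of $\cQ_{p_i}$. The forms $\epsilon_i$ vanish on $V$ and on the $\cN_o$ with $o$ special. Lemma~\ref{lem:residues} gives $\nu\le c(c+1)/2$.

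Moreover $\nu\le13$. Otherwise the planes have a common point, and the local relations at that point give $u\ge\nu-6>5$.

The rank of the form on $P/p$ is now at most
\[
 (4h+u-c+\nu)-2u\le2h-2c+\nu.
\]
This is at most $3$ for $h=0$, at most $2$ for $h=1$, and at most $4$ for $h=2$. Rank four forces $h=2$, $c=\nu=0$, $u=4$, and $\dim\overline\cM=12$. This proves (i).

\smallskip
\emph{Step 4: proof of \textup{(ii)}.}
Repeat the construction modulo $4$, counting minimal numbers of generators instead of dimensions. The nonlinear components have $4\mid\delta_i$. Let $\Lambda'$ be the quotient of $\Lambda/4$ by their lattices $\Lambda_i$. It has at most five generators, and $V\subset\cN\subset\Hom(\Lambda',\Z/4)$. Here $V\simeq(\Z/4)^4$, since $\theta$ has rank four modulo $2$ and kills a primitive vector modulo $4$. The reduction of $V$ modulo $2$ is the previous $V$, so Step~1 applies unchanged.

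The $2$-torsion of $\cN$ has dimension at most five. Applying Step~2 to the $2$-torsion of the $\cN_o$ shows that the planes through the special points contribute at most $8+5$ generators.

Any other plane has even $\delta_i$, by the equality case of (i), and satisfies $\theta(\Lambda,\Lambda_i)\subset4\Z$. If it contributes, it contributes one generator $n_i$, and $S(\cdot,n_i)=2\epsilon_i$ with $0\ne\epsilon_i\in\cQ_{p_i}$. The $n_i$ lie in the kernel of $\Lambda'\to\Hom(V,\Z/4)$, which is cyclic. So the restrictions of the $\epsilon_i$ to $\widetilde P_W$ span a space of dimension at most one. By Lemma~\ref{lem:residues}, there is at most one such plane.
\end{proof}

\section{The Isotropic Class and the Length of the Roots}\label{sec:choice}

We choose $\lambda$ so that Proposition~\ref{prop:planes} bounds $N$. We then restrict $v$ using the Riemann--Roch polynomial.

For a prime $p$, let $d_p$ be the $p$-part of $d$. Let $t_p$ be the rank of the Jordan constituent of scale $d_p$ in $T\otimes\Z_p$. Write $L_p=L\otimes\Z_p$, and recall that $\det T=\det L/d^2$.

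\begin{lemma}\label{lem:lambda}
One can choose $\lambda$ such that $\det T\ge d^{t-4}$ and, for each $p\mid d$, the lattice $L_p$ has no isotropic vector of divisibility one and one of the following holds.
\begin{enumerate}
\item[\textup{(a)}] $T\otimes\Z_p$ has a constituent of scale greater than $d_p$.
\item[\textup{(b)}] The largest scale of $L_p$ is $d_p$, and $t_p\ge t-2$.
\item[\textup{(c)}] $p=d_p=2$, $t_2=t-3$, and $q$ takes a value congruent to $1$ modulo $4$.
\end{enumerate}
\end{lemma}
\begin{proof}
By weak approximation on the quadric $q=0$, it is enough to choose $\lambda$ in $L_p$ for each $p\mid\det L$. Take it of divisibility one if possible. Otherwise write $L_p=A\oplus B$, where $B$ is the constituent of largest scale $p^a$. Here $a\ge1$, and $A$ has a nonzero unimodular constituent. If $A$ is isotropic, take $\lambda\in A$ of minimal divisibility. Then (a) holds.

If $A$ is anisotropic, its rank is at most four. So $B$ has rank at least five and splits off a hyperbolic plane $U(p^a)$. Let $A'=\{u\in A:q(u,A)\subset p^{a-1}\Z_p\}$. Suppose that a primitive $u\in A'$ has $q(u)\in2p^a\Z_p$. Adding a primitive vector of $U(p^a)$ gives an isotropic $\lambda$ of divisibility $p^{a-1}$, and (a) holds.

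If there is no such $u$, take $\lambda\in U(p^a)$. Then $d_p=p^a$ and $t_p=t-\operatorname{rk}A$. The form $q/p^{a-1}$ modulo $2p$ has no nontrivial zero on $A'/p$. For odd $p$ this gives $\operatorname{rk}A\le2$. For $p=2$, the vectors of even value form a subspace of codimension at most one and dimension at most two. So (b) holds unless $p=2$ and $\operatorname{rk}A=3$. In that case $A'/2$ is the orthogonal sum of an anisotropic plane and a vector of odd value. Its bilinear form is then nondegenerate, which forces $a=1$, and both odd residues modulo $4$ occur. This is (c).

In every case, the part of $L_p$ of scale less than $d_p$ is anisotropic and has rank at most four. Hence $\det L\ge d^{b-4}$.
\end{proof}

Fix such a $\lambda$.

\begin{proposition}\label{prop:N}
\begin{enumerate}
\item[\textup{(i)}] If $\ord_pN\ge\ord_pe$, then $T\otimes\Z_p$ has no constituent of scale greater than $d_p$. In particular it is unimodular if $p\nmid d$.
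\item[\textup{(ii)}] Either $N\mid e$, or we are in the following \emph{exceptional case}: $N\mid2e$, $t=7$, alternative \textup{(c)} holds, and exactly twelve of the $a_j$ are odd.
\item[\textup{(iii)}] Suppose that $\Phi=A_r$, that $\ord_pN=\ord_pe>0$, and that $t_p\ge6$. Then the form on $P/p$ has rank at least five, and $P_W\otimes\Z_p=Q^*\otimes\Z_p$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (i), the form on $\operatorname{pr}_W(P)$ is $p$-integral by~\eqref{eq:weights}. By Lemma~\ref{lem:lattice}(ii), so is the form on $T^\vee$. This proves (i), and the form on $T^\vee/p$ then has rank $t_p$.

Suppose that $\ord_pN>\ord_pe$. Then the form on $\operatorname{pr}_W(P)$ vanishes modulo $p$, so the form on $P/p$ has rank $t_p$. Proposition~\ref{prop:planes}(i) gives $t_p\le4$. By (i) and Lemma~\ref{lem:lambda}, alternative (c) holds with $t=7$, and twelve of the $a_j$ are odd. If $\ord_2N\ge\ord_2e+2$, the form on $P/4$ is pulled back from $T^\vee$, whose scales are $1$ and $2$. By Lemma~\ref{lem:lattice}(iv), at least fifteen of the $a_j$ are not divisible by $4$. This contradicts Proposition~\ref{prop:planes}(ii) and proves (ii).

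In (iii), the group $Q^*/Q$ is cyclic, so the form on $Q^*$ has rank one modulo $p$. The form on $P/p$ thus has rank at least $t_p-1\ge5$. By Proposition~\ref{prop:planes}, $(P_W,P)\not\subset p\Z$. Hence $P_W\not\subset pQ^*+Q$, as required.
\end{proof}

\begin{lemma}\label{lem:v}
Either $v\in\{1,2,5/2\}$ or $v\ge3$. If $v\in\{1,5/2\}$, then $q$ is even. If $v=1$, or if $v=2$ and $q$ takes a value congruent to $1$ modulo $4$, then $R/120\in\{29,30,31\}$.
\end{lemma}
\begin{proof}
By the Riemann--Roch formula of~\cite[Section~2]{FWWZ}, every value $\tau=vq(u)/2$, $u\in L$, satisfies
\begin{equation}\label{eq:RR}
 A\,\tau(\tau+1)(\tau+2)+4\tau\in\Z,\qquad A=R/720.
\end{equation}
If $\tau$ is a value, so is $4\tau$. The values generate $v\Z$ if $q$ is even, and $\frac v2\Z$ if $q$ is odd.

Let $p$ be odd and $\ord_p\tau<0$. Then $A\tau^2$ is a $p$-adic unit and $A\tau^3+4\tau\in\Z_p$. Comparing with $4\tau$ gives $240\tau\in\Z_p$. So $\ord_p\tau=-1$, and either $p=3$ and $\ord_3R=4$, or $p=5$ and $\ord_5R=3$. For $R=3375$ the congruence $A\tau^2\equiv-4\pmod5$ has no solution, so this does not occur. Comparing $\tau$ with $4\tau$ also shows that $\ord_3v\ge2$ if $3\nmid R$, and that $\ord_5v\ge1$ if $5\nmid R$.

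At $p=2$, \eqref{eq:RR} and $2^{10}\nmid R$ give $\ord_2\tau\ge-1$, with equality only if $128\mid R$. A value $\tau\equiv1\pmod 4$ forces $8\mid R$. If $q$ is even, then $q/2$ represents every $2$-adic unit. Hence $\ord_2v\ge1$ whenever $8\nmid R$.

By Corollary~\ref{cor:R}, $v$ is therefore an integer except possibly in the following cases:
\[
 \begin{array}{l|l}
 R&\\\hline
 3200,\ 3328,\ 3584,\ 3712&v\ge9/2\\
 3456&v\in\frac52\Z\\
 3321,\ 3483,\ 3564,\ 3726&v\ge10/3\\
 3250,\ 3500,\ 3625&v\ge18/5.
 \end{array}
\]
If $v=5/2$, then $q$ is even because $\ord_2\tau\ge-1$. If $v\in\{1,2\}$, then $15\mid R$, so $128\nmid R$, and $v=1$ forces $q$ to be even. In the two situations of the last assertion we also have $8\mid R$. We conclude by Corollary~\ref{cor:R}.
\end{proof}

\section{Exclusion of \texorpdfstring{$9\le b_2\le22$}{9 <= b2 <= 22}}\label{sec:proof}

We show that the bound on $\prod a_j$ is incompatible with~\eqref{eq:sum}. Note that $1\le r\le17$, so $e\le18$. For a positive integer $n$, put $\phi(n)=\sum_p(1-1/p)\ord_pn$. Then
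\begin{equation}\label{eq:phi}
 1/n\ge1-\phi(n),\qquad\phi(n)\le\tfrac12\log_2n.
\end{equation}

\begin{lemma}\label{lem:sone}
We have $s\ge2$.
\end{lemma}
\begin{proof}
Otherwise $v=d=1$, the form $q$ is even, and $D\in\{29,30,31\}$. By~\eqref{eq:Rrange}, $t\le11$, and $t\le9$ if $D=30$. The even lattice $T$ has signature $4-t\not\equiv0\pmod8$, so $\det T>1$. By Proposition~\ref{prop:N}, $N$ is a proper divisor of $e$. As $N\mid D$, either $N=1$, or $D=30$ and $N\in\{2,3,5,6\}$.

If $N=6$, then $\Phi$ is $A_{11}$ or $A_{17}$. Modulo $\Z$, the form on $T^\vee$ is the negative of that on $\operatorname{pr}_W(P)$. So $T^\vee/T$ is cyclic of order dividing $e/N\le3$. By Milgram's formula the signature of $T$ is $\pm1$ or $\pm2$ modulo $8$. This is false for $7\le t\le9$.

In the other cases we claim that $\phi(\det Q)\le r-1/2$. For $N=1$ this follows from $[Q^*:Q]\le2^r$. For $N=2,3,5$, a component of $\Phi$ has rank $m\ge e-1\ge2N-1$ and discriminant $e$. One checks that $\phi(e)+1/2\le m/N$, and the claim follows.

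Now Lemma~\ref{lem:lattice}(iii) and~\eqref{eq:phi} give
\[
 12=\sum_j\frac1{a_j}\ge\kappa-4\phi(D)-\phi(\det Q)+\phi(\det T)\ge19+r-\frac{118}{15}-\Bigl(r-\frac12\Bigr)+\frac12>12,
\]
a contradiction.
\end{proof}

The arithmetic--geometric mean inequality gives $(\kappa s/12)^\kappa\le\prod a_j$. For $\kappa\ge20$, the quantity $(12/\kappa)^\kappa$ drops by a factor greater than $4$ when $\kappa$ increases by one. Hence Lemma~\ref{lem:lattice}(iii), \eqref{eq:sum}, \eqref{eq:weights}, and $R\le3744$ yield
\begin{equation}\label{eq:main}
 G\cdot[P_W:Q]^2\cdot\frac{(2/e)^r}{[Q^*:Q]}\le F(r):=\frac{31.2^4}{128}\Bigl(\frac{12}{19+r}\Bigr)^{19+r},
\end{equation}
where
\[
 G=\frac{\Xi}{128}\Bigl(\frac{se}{2N}\Bigr)^r,\qquad \Xi=4^{t-7}v^t\det T.
\]

\begin{lemma}\label{lem:G}
We have $\Xi\ge64$, $se/N\ge\max(v,2)$, and $G\ge1$. If $(v,d,t)=(1,2,7)$, then $N\le e/2$.
\end{lemma}
\begin{proof}
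By Proposition~\ref{prop:N}(ii), $N\le de$. This settles the case $v\ge2$.

Let $v=1$. Then $q$ is even, $N\mid e$, and $d\ge2$. If $d\ge4$, then $\det T\ge64$ and $se/2N\ge2$. If $d\in\{2,3\}$, the unimodular constituent of $L_d$ is anisotropic of rank at most two, so $\det T\ge d^{t-2}$. This gives $\Xi\ge128$ unless $d=2$ and $t=7$.

In that case the unimodular constituent of $L_2$ represents twice every unit. As there is no isotropic vector of divisibility one, the constituent of scale $2$ is of even type, and so has even rank. Since $b=9$, a larger scale occurs. Thus $\det T\ge64$ and alternative (a) holds. Proposition~\ref{prop:N}(i) gives $N\le e/2$.
\end{proof}

\begin{lemma}\label{lem:typeA}
We have $\Phi=A_r$ with $6\le r\le17$.
\end{lemma}
\begin{proof}
The number $\psi=(2/e)[Q^*:Q]^{-1/r}$ depends only on the type of a component of $\Phi$. By~\eqref{eq:main}, $\psi\le F(r)^{1/r}$, and the right side decreases for $1\le r\le17$. For components $A_1,A_2,A_3,D_m,E_m$ we have $\psi>0.31>F(1)$. The following table excludes $A_4$ and $A_5$, and excludes two or more copies of $A_6$, $A_7$, or $A_8$.
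\[
 \begin{array}{c|ccccc}
 \text{component}&A_4&A_5&A_6&A_7&A_8\\\hline
 \psi>&0.267&0.232&0.206&0.185&0.1688\\
 r\ge&4&5&12&14&16\\
 F(r)^{1/r}<&0.221&0.214&0.182&0.175&0.1680
 \end{array}
\]
Larger components occur only once, since $r\le17$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\cite[Theorem~1.1]{FWWZ} and~\cite[Theorem~1.1]{FWZsix}, it suffices to exclude $9\le b\le22$. By Lemma~\ref{lem:typeA}, $e=r+1$, and~\eqref{eq:main} reads
\begin{equation}\label{eq:last}
 G\,[P_W:Q]^2\le X_r:=e\,(e/2)^rF(r).
\end{equation}
The sequence $X_r$ increases for $6\le r\le17$, and
\[
 \begin{array}{c|cccccccc}
 r&10&11&12&13&14&15&16&17\\\hline
 X_r<&16&38&92&236&630&1750&5020&14900.
 \end{array}
\]
Thus $X_r$ is smaller than each of $2^{r-1}$, $(3/2)^{r+7}$, and $46e^2$, and $X_r<e^2$ for $r\le12$. By Lemma~\ref{lem:G}, the first two bounds give $se/N<4$ and $v<3$. Two cases remain.

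\smallskip
\emph{Case 1: $N\nmid e$.}
This is the exceptional case, so $q$ is odd, $v=d=2$, and $N=2e$. Then $G\ge16$, and $D=64R/120$ with $R/120\in\{29,30,31\}$. Since $N\mid D$, we have $e\in\{8,10,12,15,16\}$. By Proposition~\ref{prop:N}(iii), the odd part of $e$ divides $[P_W:Q]$. So~\eqref{eq:last} leaves only $e=16$.

By Lemma~\ref{lem:lattice}(iii), the product of the twelve odd $a_j$ then divides $29^4$, $15^4$, or $31^4$. By~\eqref{eq:phi}, their reciprocals add up to at least $12-88/15>3$. This contradicts~\eqref{eq:sum}.

\smallskip
\emph{Case 2: $N\mid e$.}
Then $N=e$ and $s<4$. Either $d=1$, or $v=1$ and $d\in\{2,3\}$. In the second situation $t\ge8$. For $d=2$ this is Lemma~\ref{lem:G}, and for $d=3$ it holds because $T\otimes\Z_2$ is even and unimodular. So $t_p\ge6$ for all $p$, and Proposition~\ref{prop:N}(iii) gives $P_W=Q^*$.

Now~\eqref{eq:last} implies $r\ge13$ and $G<46$. This excludes $v=5/2$, where $G\ge(5/4)^{20}$, and $d=3$, where $G\ge(3/2)^{13}$. Hence $s=2$.

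If $d=1$, then $G\ge8^{t-7}$, so $t\le8$. The unimodular lattice $T$ is then odd because of its signature. Since $L=\langle\eta,\lambda\rangle\oplus T$, the form $q$ takes every odd value. So Lemma~\ref{lem:v} applies for both $d=1$ and $d=2$, and gives $D\in\{232,240,248\}$. As $e\mid D$ and $14\le e\le18$, we are left with
\[
 D=240,\qquad e\in\{15,16\},\qquad\sum_j1/a_j=6.
\]

Let $e=16$. The form $\theta$ kills a primitive vector modulo $16$, and $\ord_2D=4$. So $\theta$ has rank four modulo $2$. By Proposition~\ref{prop:N}(iii) and Lemma~\ref{lem:lattice}(iv), at least thirteen of the $a_j$ are odd. Their product divides $15^4$. Hence $\sum1/a_j\ge13-88/15>6$, a contradiction.

Let $e=15$. Then $\det P_W=15^{13}$. If $d=1$, then $\kappa\ge33$ and $\prod a_j$ divides $2^{16}15^{17}$. If $d=2$, then $\kappa\ge34$ and $\prod a_j$ divides $2^{18}15^{17}$. For $a=2^i3^j5^l$ we have
\[
 \frac1a\ge\frac7{12}-\frac i6-\frac j4-\frac{23\,l}{60}.
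\]
Indeed, the right side is positive only for $a\le10$, where the inequality is checked directly. For $a=15$ the two sides differ by $7/60$. At least two of the $a_j$ equal $N=15$, because they come from a nonlinear component. For $d=1$ we obtain
\[
 \sum_j\frac1{a_j}\ge\frac{33\cdot7}{12}-\frac{16}6-\frac{17}4-\frac{17\cdot23}{60}+\frac{14}{60}=\frac{121}{20}>6.
\]
For $d=2$ the lower bound is larger by $7/12-2/6$. This last contradiction proves the theorem.
\end{proof}

\renewcommand{\bibliofont}{\small}
\end{document}
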